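\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}

\begin{document}
\title{\bf Damping Estimates and Affine Fourier Restriction for Smooth Hypersurfaces in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Stein--Tomas theorem with affine surface measure for every compact smooth hypersurface in $\R^4$ and every $1\le p<10/7$. The endpoint $p=10/7$ holds after an arbitrarily small increase in the power of the curvature, and this increase cannot be avoided. No convexity, finite type or multiplicity condition is assumed. The main step is a damping estimate from $L^{4/3}$ to $L^4$, derived from a uniform bound for oscillatory multipliers with polynomial phases.
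\end{abstract}

\section{Introduction}

Fourier restriction to a hypersurface with vanishing curvature leads to two questions: (i) to find the admissible exponents for surface measure, as Ikromov--M\"uller \cite{IM} did in $\R^3$; (ii) to recover the Stein--Tomas exponents by damping the measure with a power of the curvature. Our subject is the second question in $\R^4$. The method also gives a result on the first.

Let $\phi$ be real-valued and smooth near $Q=[0,1]^n$, and put $H=\det D^2\phi$. We study the inequality
\begin{equation}\label{res}
\Big(\int_Q|\widehat f(\xi,\phi(\xi))|^2\,|H(\xi)|^a\,d\xi\Big)^{1/2}\le C\|f\|_{L^p(\R^{n+1})}.
\end{equation}
For $a=1/(n+2)$ the measure is affine surface measure. The $L^2$ affine restriction problem asks for (\ref{res}) with this $a$ in the Stein--Tomas range $p\le(2n+4)/(n+4)$. For $n=1$ it goes back to Sj\"olin \cite{Sj}; see also Kenig--Ponce--Vega \cite{KPV}. For $n=2$, homogeneous and mixed homogeneous phases were treated by Carbery--Kenig--Ziesler \cite{CKZ} and Palle \cite{Pa}. Li \cite{Li} then treated all smooth $\phi$, with an arbitrarily small loss in $a$ or in $p$.

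Much less is known for $n\ge3$. Oberlin \cite{Ob} obtained the range $p<4/3$ under multiplicity conditions which hold for polynomials. Stovall \cite{St} treated a class of radial polynomials. Lee--Oh \cite{LO} proved the full range for convex analytic phases of finite type when $n=3$, and the open range when $n=4$. To our knowledge the range $p>4/3$ has remained open for general $\phi$, and even for general polynomials, in every dimension $n\ge3$.

From now on $n=3$. Our main result is the following.

\begin{theorem}\label{main}
For every smooth $\phi$, inequality {\rm(\ref{res})} holds in each of the two cases
\[
{\rm(i)}\ \ p=\tfrac{10}{7},\ a>\tfrac15;\qquad\qquad
{\rm(ii)}\ \ 1\le p<\tfrac{10}{7},\ a=\tfrac15 .
\]
The constant depends only on $a$, $p$ and a bound for finitely many derivatives of $\phi$ on a fixed neighborhood of $Q$.
\end{theorem}

The pair $(p,a)=(10/7,1/5)$ is not admissible for all smooth $\phi$; see Section 6. Thus the theorem settles the problem for the class of smooth hypersurfaces in $\R^4$. We do not decide whether this pair is admissible for all polynomials, and we do not treat $n\ge4$.

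The usual route to (\ref{res}) passes through the damped operators
\[
W_{t,a}f(x)=\int_Q e^{i(x\cdot\xi+t\phi(\xi))}|H(\xi)|^a\widehat f(\xi)\,d\xi
\]
and an $L^1\to L^\infty$ bound with $a=1/2$. That bound is false in general; see Cowling--Disney--Mauceri--M\"uller \cite{CDMM} and Section 6. It survives, however, halfway to $L^2$.

\begin{theorem}\label{damp}
Let $2\le r\le4$ and $a>\frac12-\frac1r$. Then
\[
\|W_{t,a}f\|_{L^r(\R^3)}\le C|t|^{-3(\frac12-\frac1r)}\|f\|_{L^{r'}(\R^3)},
\]
with $C$ depending only on $a$, $r$ and finitely many derivatives of $\phi$. For each $r>4$ this fails for some $\phi$ and some $a>\frac12-\frac1r$.
\end{theorem}

We take the theme of uniform damping estimates from Shi \cite{Shi}, which builds on Phong--Stein \cite{PS}. There one damps by the Hessian, cuts the neighborhood of its zero set into pieces where it has constant size, and recombines the pieces by almost orthogonality, with constants depending only on the degree of the phase. Here the zero set is an arbitrary algebraic surface in $\R^3$, and a new form of almost orthogonality is needed. This is Theorem \ref{thin}: a multiplier supported near such a surface is controlled by its restrictions to convex sets of small volume. It leads to the uniform estimate of Theorem \ref{poly}. In Section 6 we use the latter to show that Knapp examples determine the critical exponent in the undamped problem, whenever that exponent exceeds $4/3$.

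Theorem \ref{thin} is close in spirit to the decoupling theorems of Li--Yang \cite{LY} and Guth--Maldague--Oh \cite{GMO}, from which we borrow the use of polynomial approximation. Those theorems do not apply directly, because the input and the output of an operator must be decomposed in compatible ways. Lemma \ref{bil} is due to Demeter--Wu \cite{DW} for the hyperbolic paraboloid. We need it for general surfaces and include a proof, which uses their orthogonality of strips. We also use the broad--narrow decomposition of Bourgain--Guth \cite{BG}, and the iteration of Pramanik--Seeger \cite{PrS}, as applied to developable surfaces in \cite{BD,Ke}.

A multiplier is a bounded, compactly supported function $m$ on $\R^3$, and $\|m\|$ is the norm of $m(D):L^{4/3}\to L^4$. We write $u_S=\one_S(D)u$; if $S\subset\R^2$, we identify it with $S\times\R$. The standard simplex is $\Delta$, and $\|q\|_\Delta=\sup_\Delta|q|$. A polytope is an intersection of boundedly many half-spaces. The symbols $\lesssim$ and $\approx$ have their usual meaning.

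\section{Preliminaries}

We collect here three orthogonality lemmas and introduce the notion of a thin set. By interpolation and scaling,
\begin{equation}\label{triv}
\|m\|\lesssim\|m\|_\infty^{1/2}\|\check m\|_\infty^{1/2}\lesssim\|m\|_\infty|\operatorname{supp}m|^{1/2},
\qquad \|m\circ A\|=|\det A|^{-1/2}\|m\|
\end{equation}
for invertible affine $A$. Multiplication of $m$ by the indicator of a polytope, or by a bump function adapted to a parallelepiped, increases $\|m\|$ by at most a constant factor.

Two known facts will be used.

\smallskip\noindent
(F1) (Decoupling for the parabola \cite{BD}.) If $\widehat u$ is supported where $|\xi_2|\le1$ and $|\xi_3-\xi_2^2|\le\ell$, then $\|u\|_4\lesssim_\delta\ell^{-\delta}(\sum_\theta\|u_\theta\|_4^2)^{1/2}$ for all $\delta>0$. The sets $\theta$ are obtained by cutting the $\xi_2$-axis into intervals of length $\ell^{1/2}$.

\smallskip\noindent
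(F2) (Hartman--Nirenberg \cite{HN}.) If $P$ is smooth and $D^2P$ has constant rank $r$, then the level sets of $\nabla P$ are locally affine subspaces of codimension $r$.

\smallskip
Call a finite family $\cS$ of polytopes \emph{regular} if each member lies in a parallelepiped (or in a parallelogram times $\R$) and the doubles of these have bounded overlap.

\begin{lemma}\label{orth}
If $\cS$ is regular, then for $s=4/3$ and $s=4$,
\[
\Big(\sum_S\|f_S\|_{4/3}^4\Big)^{1/4}\lesssim\|f\|_{4/3},\qquad
\Big\|\sum_S(g^S)_S\Big\|_s\lesssim\Big(\sum_S\|g^S\|_s^{4/3}\Big)^{3/4}.
\]
\end{lemma}
\begin{proof}
Let $\psi_S$ be a bump function equal to one on the parallelepiped and supported in its double. The map $f\mapsto(\psi_S(D)f)_S$ is bounded from $L^1$ to $\ell^\infty L^1$ and from $L^2$ to $\ell^2L^2$. The map $(g^S)\mapsto\sum\psi_S(D)g^S$ is bounded from $\ell^1L^1$ to $L^1$ and from $\ell^2L^2$ to $L^2$. Interpolating and using $\one_S=\one_S\psi_S$ gives the first inequality, and the second for $s=4/3$. The case $s=4$ is dual to the first inequality.
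\end{proof}

The next lemma turns a decoupling inequality into an inequality between operator norms.

\begin{lemma}\label{transfer}
Let $E$ be compact, let $\{\theta\}$ be finitely many disjoint polytopes, and let $\cS$ be a regular family, possibly empty. Suppose that $B\ge1$ and
\begin{equation}\label{primal}
\|u\|_4\le A\Big(\sum_\theta\|u_\theta\|_4^2\Big)^{1/2}+B\Big(\sum_{S\in\cS}\|u_S\|_4^4\Big)^{1/4}
\end{equation}
for all $u\in L^2$ with $\widehat u$ supported in $E$. Then every multiplier $m$ supported in $E$ satisfies
\[
\|m\|\lesssim A^2\max_\theta\|m\one_\theta\|+B^2\max_S\|m\one_S\|.
\]
\end{lemma}
\begin{proof}
Let $\|f\|_{4/3}=1$. Apply the Hahn--Banach theorem to the functional $u\mapsto\langle u,f\rangle$. By (\ref{primal}) there are functions $f^\theta,f^S$ with
\[
\sum\|f^\theta\|_{4/3}^2\le A^2,\qquad \sum\|f^S\|_{4/3}^{4/3}\le B^{4/3},\qquad
\widehat f=\sum\one_\theta\widehat{f^\theta}+\sum\one_S\widehat{f^S}\ \text{ a.e. on }E.
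\]
Put $f''=\sum(f^S)_S$ and $f'=f-f''$. Lemma \ref{orth} gives $\|f'\|_{4/3}\lesssim B$ and $\|m(D)f''\|_4\lesssim B\max\|m\one_S\|$. For $u=m(D)f'$ we have
\[
u_\theta=(m\one_\theta)(D)f^\theta,\qquad u_S=(m\one_S)(D)f'_S .
\]
Insert these into (\ref{primal}) and apply Lemma \ref{orth} to $f'$.
\end{proof}

Pieces which are separated both in frequency and in space can be summed without any loss. The proof is Minkowski's inequality, as in the tensorization argument of Beckner \cite{Be}.

\begin{lemma}\label{mink}
Let the multipliers $m_j$ be supported in the members $\theta_j$ of a regular family, and let $k_j$ be their convolution kernels. If the balls $B(z_j,R)$ have bounded overlap, then
\[
\Big\|\sum_jm_j\Big\|\lesssim\max_j\|m_j\|+\sum_j\|k_j\|_{L^2(|x-z_j|>R)}.
\]
\end{lemma}
\begin{proof}
Tile $\R^3$ by cubes of side $R$ and expand
\[
\sum_j\langle m_j(D)f,g\rangle=\sum_{I,I',j}\langle m_j(D)(f\one_I),g\one_{I'}\rangle .
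\]
Call $(I,I',j)$ active if $I'-I$ meets $B(z_j,R)$. By Young's inequality, the inactive terms contribute at most the last sum in the lemma, times $\|f\|_{4/3}\|g\|_{4/3}$. In an active triple, any two entries determine the third up to $O(1)$ choices. Summing over active $j$, put
\[
a_{II'}=\sum_j\|(f\one_I)_{\theta_j}\|_{4/3},\qquad b_{II'}=\sum_j\|(g\one_{I'})_{\theta_j}\|_{4/3}.
\]
The active terms contribute at most $\max\|m_j\|$ times
\[
\sum_{I,I'}a_{II'}b_{II'}\le\|a\|_{\ell^{4/3}_I\ell^4_{I'}}\|b\|_{\ell^4_I\ell^{4/3}_{I'}}
\le\|a\|_{\ell^{4/3}_I\ell^4_{I'}}\|b\|_{\ell^{4/3}_{I'}\ell^4_I}.
\]
By Lemma \ref{orth} this is $\lesssim\|f\|_{4/3}\|g\|_{4/3}$.
\end{proof}

Fix $0<\ep<1/2$. Constants may depend on $\ep$.

\begin{defn}
For a multiplier $m$, let
\[
\|m\|_*=\sup_T|T|^{-\ep}\|m\one_T\|,
\]
the supremum being over all simplices $T$. A compact set $Z$ is \emph{thin} if for every $\gamma>0$ it has a neighborhood $U$ such that $\|m\|\le\gamma\|m\|_*$ for all $m$ supported in $U$.
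\end{defn}

By (\ref{triv}), $\|m\|_*$ is finite, and $\|m\circ A\|_*=|\det A|^{\ep-1/2}\|m\|_*$. Triangulation shows that for every bounded polytope $\Pi$,
\begin{equation}\label{small}
\|m\one_\Pi\|\lesssim|\Pi|^\ep\|m\|_*,\qquad\|m\one_\Pi\|_*\lesssim\|m\|_* .
\end{equation}
Hence compact subsets of a plane are thin. Thinness is affine invariant. By a smooth partition of unity, it is also local: $Z$ is thin if each of its points has a thin compact neighborhood in $Z$.

\begin{lemma}\label{normal}
Let $m\ne0$ be supported in a simplex $T_0$. There is an affine map $A$ from $\Delta$ onto a simplex $T\subset T_0$ such that $m^\sharp=(m\one_T)\circ A$ satisfies
\[
\|m^\sharp\|_*\lesssim\|m^\sharp\|,\qquad\|m\|_*\approx|T|^{1/2-\ep}\|m^\sharp\|.
\]
\end{lemma}
\begin{proof}
Take a simplex which nearly attains $\|m\|_*$ and triangulate its intersection with $T_0$. One of the pieces $T$ has $|T|^{-\ep}\|m\one_T\|\approx\|m\|_*$. Now rescale and use (\ref{small}).
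\end{proof}

\section{Multipliers Supported near a Smooth Surface}

In this section $\phi$ is a function of two variables, and points of $\R^3$ are written $(\xi,\xi_3)$ with $\xi\in\R^2$. We show that the graph of $\phi$ is locally thin when $\phi$ is analytic and semialgebraic and $D^2\phi$ has constant rank.

Suppose first that $\det D^2\phi\ne0$ near a convex compact set $\Omega$. Given $\xi,\xi'\in\Omega$, put $v=\nabla\phi(\xi')-\nabla\phi(\xi)$ and let $e$ be a unit vector orthogonal to $v$. We call the pair \emph{$c$-good} if $\xi\ne\xi'$ and
\[
|v|\ge c|\xi-\xi'|,\qquad|D^2\phi(\xi)(e,e)|\ge c,\qquad|D^2\phi(\xi')(e,e)|\ge c .
\]
It is \emph{good} if it is $c$-good for some $c>0$.

Partition $\Omega$ into convex polygons $\theta$ of diameter $\lesssim\sigma$ and area $\approx\sigma^2$. Let $u\in L^2$ have Fourier support in
\[
E_\sigma=\{(\xi,\xi_3):\ \xi\in\Omega,\ |\xi_3-\phi(\xi)|\le\sigma^4\}.
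\]
For a union $A$ of sets $\theta$, write $\cD(A)=(\sum_{\theta\subset A}\|u_\theta\|_4^2)^{1/2}$.

\begin{lemma}\label{bil}
If all pairs in $A_1\times A_2$ are $c$-good and at distance at least $c$, then for every $\delta>0$,
\[
\|u_{A_1}u_{A_2}\|_2\lesssim_{c,\delta}\sigma^{-\delta}\cD(A_1)\cD(A_2).
\]
\end{lemma}
\begin{proof}
Whenever we subdivide, each $\theta$ is assigned as a whole to the piece containing a marked point of $\theta$. This moves boundaries by $O(\sigma)$, which is harmless because all pieces will have width at least $\sigma$.

Let $0<\alpha<1/10$, $\rho=\sigma^\alpha$ and $K=\sigma^{-\alpha^2}$, with $\sigma$ small. Let $B(c,s)$ be the best constant in
\[
\|u_{A_1}u_{A_2}\|_2\le B(c,s)\cD(A_1)\cD(A_2)
\]
when $A_1,A_2$ lie in discs of radius $s$ whose centers form a $c$-good pair at distance at least $s/\rho$. For $s\le K\sigma/\rho$, the Cauchy--Schwarz inequality gives $B(c,s)\lesssim(K/\rho)^2$. For larger $s$ we claim that
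\begin{equation}\label{rec}
B(c,s)\lesssim_c B(c',s/K)+K^{C}B(c',\rho s/K),
\end{equation}
where $c'=c'(c)>0$ and $C$ is absolute.

All our orthogonality statements rest on one observation. Suppose that two points of $E_\sigma$ lying over $\eta_1+h$ and $\eta_2$ have the same sum as two points lying over $\eta_1$ and $\eta_2+h$. Then
\begin{equation}\label{par}
|\phi(\eta_1+h)-\phi(\eta_1)-\phi(\eta_2+h)+\phi(\eta_2)|\le4\sigma^4 .
\end{equation}

\medskip\noindent{\bf Step 1. Decomposition into strips.}
Let $v,e$ belong to the pair of centers, and put $w=\rho s$. If $\eta_j$ and $\eta_j+h$ lie in the $j$th disc, then (\ref{par}) gives $|v\cdot h|\lesssim s^2$. Since $|v|\gtrsim s/\rho$, the component of $h$ orthogonal to $e$ is $O(w)$. Cut $A_1$ into strips $a$ and $A_2$ into strips $b$, all parallel to $e$ and of width $w$. The products $u_au_b$ have boundedly overlapping Fourier supports, so
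\[
\|u_{A_1}u_{A_2}\|_2^2\lesssim\sum_{a,b}\|u_au_b\|_2^2 .
\]
Cut each strip $a$ into consecutive pieces $a_i$ of length $s/K$, and set
\[
N_a=\max_i|u_{a_i}|,\qquad M_a=K^2\max_{|i-i'|\ge3}|u_{a_i}u_{a_{i'}}|^{1/2}.
\]
Do the same for $b$. Since $|u_a|\lesssim N_a+M_a$, and likewise for $b$, we have
\[
|u_au_b|\lesssim N_a|u_b|+|u_a|N_b+M_aM_b .
\]

\medskip\noindent{\bf Step 2. The narrow terms.}
The set $a_i$ has diameter $O(s/K)$. So the products $u_{a_i}u_{b_l}$ are almost orthogonal in $l$, and
\[
\|N_au_b\|_2^2\lesssim\sum_{i,l}\|u_{a_i}u_{b_l}\|_2^2\lesssim B(c/2,s/K)^2\cD(a)^2\cD(b)^2 .
\]
Here we used that moving the centers by $O(s)$ keeps the pair $c/2$-good. The term $|u_a|N_b$ is symmetric.

\medskip\noindent{\bf Step 3. The broad term.}
Let $|i-i'|\ge3$, and suppose $\eta_1,\eta_1+h\in a_i$ and $\eta_2,\eta_2+h\in a_{i'}$. Write $k=\eta_1-\eta_2$. Then
\[
h=h_1e+O(w),\qquad k=k_1e+O(w),\qquad |k_1|\ge s/K\gg w .
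\]
The expression in (\ref{par}) is an average of $D^2\phi(h,k)$ over a parallelogram on which $D^2\phi(e,e)$ has one sign and size at least $c/2$. Hence $|h_1k_1|\lesssim w|k_1|+w|h_1|+\sigma^4$, and therefore $|h_1|\lesssim w$. Cutting $a_i$ and $a_{i'}$ into squares $\omega,\omega'$ of side $w$, we obtain
\[
\|u_{a_i}u_{a_{i'}}\|_2^2\lesssim\sum_{\omega,\omega'}\|u_\omega u_{\omega'}\|_2^2 .
\]

Points of $\omega$ and $\omega'$ differ by a vector $k$ of length between $s/K$ and $O(s)$, whose direction is $\pm e+O(\rho K)$. Their gradients differ by $Mk+O(|k|^2)$, where $M$ is the Hessian at one of them. A unit vector $e'\perp Mk$ satisfies
\[
M(e',e')=\det M\cdot M(k,k)/|Mk|^2 .
\]
So these pairs are $c'$-good. Split $\omega$ and $\omega'$ into $O(K^2)$ pieces of radius $\rho s/K$. This gives
\[
\|M_a\|_4^2\lesssim K^CB(c',\rho s/K)\cD(a)^2 .
\]
The same holds for $M_b$. Using $\|M_aM_b\|_2\le\|M_a\|_4\|M_b\|_4$ and summing over $a$ and $b$, we get (\ref{rec}).

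\medskip\noindent{\bf Step 4. Iteration.}
The original sets can be split into discs of radius $\approx\rho$ at a cost $\rho^{-C}$. The iteration of (\ref{rec}) ends after at most $\alpha^{-2}$ steps. Along any branch, at most $\alpha^{-1}$ of these steps carry the factor $K^C$. The total constant is therefore $O_{c,\alpha}(\sigma^{-C\alpha})$ with $C$ absolute. Take $\alpha$ small.
\end{proof}

\begin{prop}\label{curved}
Let $\phi$ be analytic and semialgebraic near $\xi_0$, with $\det D^2\phi(\xi_0)\ne0$. Then the graph of $\phi$ over a small compact neighborhood of $\xi_0$ is thin.
\end{prop}
\begin{proof}
{\bf Step 1. Coordinates.}
An asymptotic curve is a curve in $\R^2$ whose tangent is null for $D^2\phi$. We construct smooth coordinates $(y_1,y_2)$ near $\xi_0$ whose level curves are line segments, and such that every straight asymptotic curve is a level curve.

If $\det D^2\phi>0$, any linear coordinates will do. Otherwise the asymptotic curves form two transverse analytic foliations. After a linear change, near $\xi_0$ one is nearly horizontal and the other nearly vertical. In a small square, replace each leaf near $\xi_0$ by the chord joining its endpoints on opposite sides. These chords form two transverse smooth foliations, and they define $y_1,y_2$.

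Choose a smaller neighborhood which $\nabla\phi$ maps diffeomorphically onto a disc. Inside it choose a coordinate square $\Omega$ around $\xi_0$, normalized to be $0\le y_1,y_2\le1$.

\medskip\noindent{\bf Step 2. Existence of good pairs.}
We claim that there is an $L$ with the following property: any $L$ points of $\Omega$, no two of which share a value of $y_1$ or of $y_2$, contain a good pair. This is clear if $\det D^2\phi>0$, so assume $\det D^2\phi<0$.

Let $M(p)$ be the inverse of $D^2\phi$ at the point $(\nabla\phi)^{-1}(p)$. Put $p=\nabla\phi(\xi)$ and $p'=\nabla\phi(\xi')$. The pair $\xi,\xi'$ fails to be good exactly when $p'-p$ is null for $M(p)$ or for $M(p')$. Suppose that no pair is good. Order the points, and color each pair by the endpoint at which this happens and by which of the two null line fields is involved.

By Ramsey's theorem we find points $p_1,\dots,p_{L'}$, with $L'$ as large as we please, such that $p_j$ lies on a fixed null line $\ell_i$ through $p_i$ whenever $j>i$. (We reverse the order if necessary.) For $i\le L'-2$ the line $\ell_i$ contains the last two points. So these lines all coincide with one line $\ell$, with direction $v$ say.

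The function $M(p)v\cdot v$ on the chord $\ell$ of the disc is analytic and belongs to a semialgebraic family. Hence it vanishes identically or has a uniformly bounded number of zeros \cite{BCR}. For $L'$ large it vanishes identically. The curve $\xi(t)=(\nabla\phi)^{-1}(p_1+tv)$ then satisfies
\[
\xi'\cdot v=0,\qquad D^2\phi(\xi',\xi')=\xi'\cdot v=0 .
\]
It is thus a straight asymptotic arc. By analyticity its whole leaf is straight, so it is a level curve of $y_1$ or $y_2$. It contains two of our points, a contradiction.

\medskip\noindent{\bf Step 3. Decoupling.}
Let $K$ be a large integer. Cut $\Omega$ along level curves into $K$ rows and $K$ columns. Let $\cS$ consist of the rows, the columns, and the intersections of a row with a column. This is a regular family of convex quadrilaterals of area $O(1/K)$.

Consider the $L$-tuples whose points differ pairwise by at least $1/K$ in both coordinates. By Step 2 and compactness, there is $c=c(K)>0$ such that each of them contains a $2c$-good pair. Refine the grid into coordinate squares $\tau$, whose number $J$ depends on $K$, so small that a $2c$-good pair from such a tuple stays $c$-good when its points move within their squares. Refine it further into coordinate squares $\theta$ of side $\sigma$.

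Let $\widehat u$ be supported in $E_\sigma$ and fix $x$. Call $\tau$ significant if $|u_\tau(x)|\ge|u(x)|/(2J)$. The other squares contribute at most $|u(x)|/2$ in total. If the significant squares are covered by $3L$ rows and $3L$ columns, inclusion--exclusion gives $|u(x)|\lesssim\max_{S\in\cS}|u_S(x)|$, with a constant independent of $K$. Otherwise we can select $L$ significant squares one by one, each outside the rows and columns equal or adjacent to those already used. Two of them, $\tau$ and $\tau'$, satisfy the hypothesis of Lemma \ref{bil}, and $|u(x)|\le2J|u_\tau(x)u_{\tau'}(x)|^{1/2}$.

It follows that (\ref{primal}) holds with $A=C_K\sigma^{-\ep/2}$ and $B\approx1$. By Lemma \ref{transfer} and (\ref{small}), every $m$ supported in $E_\sigma$ satisfies
\[
\|m\|\lesssim\big(C_K^2\sigma^{-\ep}\sigma^{2\ep}+K^{-\ep}\big)\|m\|_* .
\]
Choose $K$ large, and then $\sigma$ small.
\end{proof}

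\begin{prop}\label{flat}
If $\phi$ is smooth and $D^2\phi$ has constant rank $0$ or $1$ near $\xi_0$, then the graph of $\phi$ over a small compact neighborhood of $\xi_0$ is thin.
\end{prop}
\begin{proof}
In rank $0$ the graph is planar. In rank $1$, by (F2), each point lies on a segment along which $\nabla\phi$ is constant. These segments are the rulings, and their direction is the kernel of $D^2\phi$.

Fix an integer $J>8/\ep$ and let $\ell$ be small. Let $m$ be supported within $\ell^{J+4}$ of the graph. At a cost $O(\ell^{-2})$ we may assume that it is supported over a square of side $\ell$.

Suppose that it is also supported within $O(w)$ of a ruling, where $\ell^{1+J/2}\le w\le\ell$. Let $y$ be the signed distance to that ruling. By Taylor's formula, after subtracting an affine function,
\[
\phi=by^2+O(\ell w^2),\qquad |b|\approx1 .
\]
By (F1), rescaled, and Lemma \ref{transfer} with $\cS$ empty, we may restrict $m$ to a parallel strip of width $w\ell^{1/2}$ at a cost $O(\ell^{-\ep/4})$. The direction of the rulings varies by $O(w)$ in the region considered. Hence the new strip lies within $O(w\ell^{1/2})$ of a ruling.

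Start with $w=\ell$ and repeat $J$ times. By (\ref{small}),
\[
\|m\|\lesssim_J\ell^{-2-\ep J/4}\,\ell^{\ep J/2}\|m\|_* .
\]
The factor on the right tends to zero with $\ell$.
\end{proof}

\section{Oscillatory Multipliers with Polynomial Phases}

We now pass to estimates which are uniform over all polynomials on $\R^3$ of a given degree. The first one is a loose analogue of the almost orthogonality of the pieces near a root in \cite{PS,Shi}.

\begin{theorem}\label{thin}
Let $N\ge1$.

{\rm(i)} For every $\gamma>0$ there is an $\eta>0$ with the following property. If $q\ne0$ has degree at most $N$ and $m$ is supported in $\Delta\cap\{|q|\le\eta\|q\|_\Delta\}$, then $\|m\|\le\gamma\|m\|_*$.

{\rm(ii)} If $\chi\in C_0^\infty(\R)$, then $\|\chi(q)m\|_*\le C(N,\chi,\ep)\|m\|_*$ for all $q$ of degree at most $N$ and all multipliers $m$.
\end{theorem}
\begin{proof}
Let $\mathcal Q_j$ be the class of polynomials depending on at most $j$ linear forms. It is affine invariant, and closed in each degree. Write $Z(q)$ for the zero set of $q$, and consider the assertion
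\[
(T_j)\qquad\text{for every nonzero $q\in\mathcal Q_j$, all compact subsets of $Z(q)$ are thin.}
\]
The assertion $(T_1)$ is true because $Z(q)$ is then a finite union of planes. The two steps below complete the proof by induction on $j$.

\medskip\noindent{\bf Step 1. $(T_j)$ implies (i) and (ii) for $q\in\mathcal Q_j$.}
The set of $q\in\mathcal Q_j$ with degree at most $N$ and $\|q\|_\Delta=1$ is compact. For $q$ near $q_0$ and $\eta$ small, $\Delta\cap\{|q|\le\eta\}$ lies in any prescribed neighborhood of $\Delta\cap Z(q_0)$. This gives (i).

For (ii), we may assume $\chi(q)m\ne0$ and apply Lemma \ref{normal} to it. The resulting multiplier is supported where $|q\circ A|\lesssim1$, and its two norms are comparable. By (i) this forces $\|q\circ A\|_\Delta\lesssim1$. So $\chi(q\circ A)$ agrees on $\Delta$ with a bump function having bounded derivatives, and
\[
\|\chi(q)m\|_*\lesssim|T|^{-\ep}\|\chi(q)m\one_T\|\lesssim|T|^{-\ep}\|m\one_T\|\le\|m\|_* .
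\]

\medskip\noindent{\bf Step 2. $(T_j)$ implies $(T_{j+1})$ for $j=1,2$.}
We may assume that $q=q(\xi_1,\dots,\xi_{j+1})$ is square free and involves $\xi_{j+1}$. There is a nonzero polynomial $q'(\xi_1,\dots,\xi_j)$ such that, near each point of $Z(q)\setminus Z(q')$, the set $Z(q)$ is an analytic semialgebraic graph whose Hessian has constant rank. Indeed, multiply the leading coefficient and the discriminant of $q$ in $\xi_{j+1}$ by a nonzero polynomial vanishing wherever the rank on some branch is not locally constant. The latter set is semialgebraic of dimension less than $j$ \cite{BCR}. By Propositions \ref{curved} and \ref{flat}, compact subsets of $Z(q)\setminus Z(q')$ are thin.

Let $Z\subset Z(q)$ be compact. By affine invariance we may assume that it lies in the interior of $\Delta$. Fix $\chi_0\in C_0^\infty$ with $\chi_0=1$ on $[-1,1]$, and for $m$ supported near $Z$ write
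\[
m=\chi_0(q'/\eta)m+(1-\chi_0(q'/\eta))m .
\]
By (ii) for $\mathcal Q_j$, both terms have $*$-norm $\lesssim\|m\|_*$, uniformly in $\eta$. By (i) for $\mathcal Q_j$, the first term has norm at most $\gamma\|m\|_*$ if $\eta$ is small. Fix such an $\eta$. The set $Z\cap\{|q'|\ge\eta\}$ is thin. So the second term also has norm at most $\gamma\|m\|_*$, once $m$ is supported close enough to $Z$.
\end{proof}

Call a simplex \emph{flat for $P$} if $P$ is within $1$ of an affine function on it.

\begin{theorem}\label{poly}
Let $P,G$ be real polynomials of degree at most $N$, let $\chi\in C_0^\infty(\R)$, and let $T_0$ be a simplex. Suppose that every simplex in $T_0$ which is flat for $P$ and meets $\{\chi(G)\ne0\}$ has volume at most $V$. Then
\[
\|e^{iP}\chi(G)\one_{T_0}\|\le C(N,\chi,\ep)\,|T_0|^\ep\,V^{1/2-\ep}.
\]
\end{theorem}
\begin{proof}
We may assume that the multiplier is nonzero. Apply Lemma \ref{normal}, and keep the names $P,G$ for the rescaled polynomials. We obtain a simplex $T\subset T_0$ and a multiplier
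\begin{equation}\label{ext}
m=e^{iP}\chi(G)\one_\Delta\ne0\qquad\text{with}\qquad\|m\|_*\lesssim\|m\| .
\end{equation}
Subtracting an affine function from $P$ does not change the norms. So we assume that $P$ has no terms of degree at most one, and put $\lambda=\|P\|_\Delta$. We shall prove that (\ref{ext}) implies
\begin{equation}\label{claim}
\|m\|\lesssim(1+\lambda)^{-3/4}.
\end{equation}

This suffices. Shrink $\Delta$ by a small multiple of $(1+\lambda)^{-1/2}$ toward a point where $\chi(G)\ne0$. The result is flat for $P$, so $|T|(1+\lambda)^{-3/2}\lesssim V$. The $*$-norm of the original multiplier is therefore
\[
\lesssim|T|^{1/2-\ep}(1+\lambda)^{-3/4}\lesssim V^{1/2-\ep},
\]
and its norm is at most $|T_0|^\ep$ times its $*$-norm.

Suppose that (\ref{claim}) fails along a sequence. Then $\lambda\to\infty$ by (\ref{triv}), and we may assume $P/\lambda\to P_0$, where $D^2P_0\not\equiv0$. By (\ref{ext}) and Theorem \ref{thin}(i), $\|G\|_\Delta$ stays bounded, and hence so do all derivatives of $\chi(G)$ on $\Delta$.

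Let $r\ge1$ be the maximal rank of $D^2P_0$. Let $q$ be the product of a nonzero $r\times r$ minor of $D^2P_0$ and the four affine functions defining the faces of $\Delta$. By Theorem \ref{thin} and (\ref{ext}) we can fix $\eta$ so that $\|\chi_0(q/\eta)m\|\le\|m\|/2$ along the whole sequence. Thus
\[
\|m\|\le2\|bm\|,\qquad b=(1-\chi_0(q/\eta))\one_\Delta .
\]
The function $b$ is smooth and supported in the interior of $\Delta$, and $D^2P_0$ has rank $r$ on its support. From here on constants may depend on $P_0$ and $\eta$.

\medskip\noindent{\bf Case (i). $r=3$.}
By stationary phase the kernel of $bm$ is $O(\lambda^{-3/2})$. Then (\ref{triv}) gives (\ref{claim}), a contradiction.

\medskip\noindent{\bf Case (ii). $r=1$ or $2$.}
By a finite partition of unity and the constant rank theorem, it is enough to treat $b$ supported in a small ball near which $\nabla P_0=\Psi\circ\pi$. Here $\pi$ is a submersion into $\R^r$ and $\Psi$ is a bi-Lipschitz embedding. By (F2) the fibers of $\pi$ are pieces of affine subspaces.

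Let $K$ be large and take a smooth partition of unity $\sum_{j\in\mathbb Z^r}\beta(\cdot-j)=1$ on $\R^r$. Put
\[
m_j=b\,\beta(K\pi-j)\,m .
\]
The factor $b\,\beta(K\pi-j)$ is a bump function adapted to a box $\theta_j$ around a fiber of $\pi$, with $r$ sides of length $O(1/K)$. These boxes form a regular family, since $\pi$ varies by $O(1/K)$ on their doubles. By (\ref{small}), $\|m_j\|\lesssim K^{-\ep}\|m\|_*$.

Let $z_j=-\lambda\Psi(j/K)$. For fixed $K$ and far along the sequence, $|\nabla P+z_j|\lesssim\lambda/K$ on the support of $m_j$. Integration by parts shows that the kernel of $m_j$ has $L^2$ norm $O_K(\lambda^{-1})$ outside $B(z_j,C\lambda/K)$. These balls have bounded overlap, independently of $K$. Lemma \ref{mink} and (\ref{ext}) now give
\[
\|m\|\lesssim K^{-\ep}\|m\|+C_K\lambda^{-1}.
\]
Taking $K$ large, we again obtain (\ref{claim}) and a contradiction.
\end{proof}

\section{Proof of the main results}

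We return to a smooth function $\phi$ of three variables. Below, $\ep>0$ is arbitrarily small, and the constants $C$ in exponents are absolute. The failure asserted in Theorem \ref{damp} for $r>4$ is shown in Section 6.

\begin{proof}[Proof of Theorem \ref{damp}]
Let $\chi\in C_0^\infty(\R\setminus\{0\})$, $0<\kappa\lesssim1$ and $t>0$. The case $t<0$ is symmetric. We claim that
\begin{equation}\label{dyadic}
\|\one_Q\,\chi(H/\kappa)e^{it\phi}\|\lesssim\kappa^{-1/4-C\ep}\,t^{-3/4}.
\end{equation}
Interpolation with $L^2$ then bounds the $L^{r'}\to L^r$ norm by $\kappa^{-(\frac12-\frac1r)-C\ep}t^{-3(\frac12-\frac1r)}$. For a suitable $\chi$ we have $|H|^a=\sum_\kappa\kappa^a\chi(H/\kappa)$, with $\kappa$ dyadic. Summation proves the theorem.

If $t^3\kappa\lesssim1$, then (\ref{dyadic}) follows from (\ref{triv}). Two cases remain, separated by an absolute constant $C_0$ chosen below.

\medskip\noindent{\bf Case (i). $\kappa^{-1/3}\ll t\le\kappa^{-C_0}$.}
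Cut $Q$ into $O(t^{3\ep})$ simplices $T_0$ of diameter $O(t^{-\ep})$. On each of them replace $\phi$ by a Taylor polynomial $\phi_0$ of degree $O(1/\ep)$, with error $O(t^{-10})$ in $C^2$. Replace $H$ by $H_0=\det D^2\phi_0$. The multiplier changes by $O(t^{-7})$, which is acceptable by (\ref{triv}).

Let $T$ be flat for $t\phi_0$. After rescaling $T$ to $\Delta$, this polynomial has bounded coefficients modulo affine functions. Hence $t^3|H_0|\,|T|^2\lesssim1$ on $T$. If $T$ meets $\{\chi(H_0/\kappa)\ne0\}$, it follows that $|T|\lesssim(t^3\kappa)^{-1/2}$.

Theorem \ref{poly}, with $P=t\phi_0$ and $G=H_0/\kappa$, now bounds the left side of (\ref{dyadic}) by a constant times $t^{C\ep}(t^3\kappa)^{-1/4}$. Finally $t^{C\ep}\le\kappa^{-CC_0\ep}$.

\medskip\noindent{\bf Case (ii). $t>\kappa^{-C_0}$.}
It suffices to replace $\one_Q$ by a smooth cutoff equal to one on $Q$, and to bound the kernel by a constant times $\kappa^{-1/2-3\ep}t^{-3/2}$.

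Use a smooth partition of unity into $O(\kappa^{-6})$ balls of radius a small multiple of $\kappa^2$. At the center $\xi_0$ of a relevant ball, all eigenvalues of $M=D^2\phi(\xi_0)$ have size $\gtrsim\kappa$. In the variable $y$ given by $\xi=\xi_0+\kappa^2|M|^{-1/2}y$, the phase $\kappa^{-4}\phi$ has uniformly nondegenerate Hessian and bounded higher derivatives. The derivatives of the amplitude are bounded by powers of $1/\kappa$. Stationary phase \cite[Theorems 7.7.1 and 7.7.5]{Ho} therefore bounds the kernel at $x$ by a constant times
\[
\nu\,\kappa^{-1/2}t^{-3/2}+\kappa^{-C}t^{-5/2},
\]
where $\nu$ is the number of solutions of $\nabla\phi(\xi)=-x/t$ with $|H(\xi)|\approx\kappa$. The second term is acceptable if $C_0$ is large.

To estimate $\nu$, note that each solution $\xi_*$ satisfies $|\nabla\phi(\xi)-\nabla\phi(\xi_*)|\gtrsim\kappa|\xi-\xi_*|$ on a ball of radius $\approx\kappa$. On the double of a cube of side $\kappa^\ep$, approximate $\phi$ in $C^2$ within $O(\kappa^{10})$ by a polynomial of degree $O(1/\ep)$. For small $\kappa$, distinct solutions in the cube give distinct nondegenerate solutions of the corresponding polynomial system. By B\'ezout's theorem there are $O_\ep(1)$ of them. Hence $\nu\lesssim\kappa^{-3\ep}$. For $\kappa\approx1$ this bound already follows from the separation of the solutions.
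\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $a>1/5$. The square of the left side of (\ref{res}) is at most a constant times
\[
\iint|\langle W_{t-s,a}f(\cdot,s),f(\cdot,t)\rangle|\,ds\,dt .
\]
Theorem \ref{damp} with $r=10/3$ bounds the integrand by a constant times
\[
|t-s|^{-3/5}\|f(\cdot,s)\|_{10/7}\|f(\cdot,t)\|_{10/7}.
\]
The Hardy--Littlewood--Sobolev inequality gives (i).

For (ii), let $I_\kappa$ be the integral of $|\widehat f(\xi,\phi(\xi))|^2$ over $Q\cap\{\kappa\le|H|<2\kappa\}$. We have $I_\kappa\lesssim\|f\|_1^2$, and by (i), $I_\kappa\lesssim\kappa^{-1/5-\ep}\|f\|_{10/7}^2$. For $p<10/7$, interpolation gives
\[
I_\kappa\lesssim\kappa^{-(1/5+\ep)\vartheta}\|f\|_p^2,\qquad \vartheta=\frac{10}{3p'}<1 .
\]
If $\ep$ is small, $\sum_\kappa\kappa^{1/5}I_\kappa\lesssim\|f\|_p^2$, the sum being over dyadic $\kappa\lesssim1$.
\end{proof}

\section{Undamped estimates and counterexamples}

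Theorem \ref{poly} is also informative when no damping factor is present. For $t\ge1$, let $V(t)$ be the supremum of the volumes of simplices in $Q$ which are flat for $t\phi$. Let $\beta$ be the supremum of all $b$ with $V(t)\lesssim t^{-b}$. Taylor's formula shows that $\beta\le3/2$.

\begin{theorem}
Let $\phi$ be smooth, with $\beta>1$. Then {\rm(\ref{res})} with $a=0$ holds if $p'>2+2/\beta$ and fails if $p'<2+2/\beta$.
\end{theorem}
\begin{proof}
Argue as in Case (i) of Section 5, now with $G=0$ and $\chi(0)=1$. A simplex which is flat for $t\phi_0$ is flat for $t\phi/2$ when $t$ is large. So $\|\one_Qe^{it\phi}\|\lesssim(1+|t|)^{-b/2}$ for every $b<\beta$.

For $2\le q\le4$, the $L^{q'}\to L^q$ norm is then $\lesssim(1+|t|)^{-b(1-2/q)}$. If $q>2+2/\beta$ and $b$ is close to $\beta$, this function belongs to $L^{q/2}(dt)$. Young's inequality in $t$ gives (\ref{res}) for $p'=q$. Larger $p'$ follow by interpolation with $p=1$.

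Conversely, let $T$ be flat for $t\phi$. The graph over $T$ lies in a parallelepiped of volume $O(|T|/t)$. Knapp's example shows that (\ref{res}) implies $|T|\lesssim(|T|/t)^{2/p'}$. Hence $\beta\ge2/(p'-2)$.
\end{proof}

We close by explaining why the exponents in Theorems \ref{main} and \ref{damp} cannot be improved. Knapp's example near a point where $H\ne0$ shows that $p\le10/7$ is necessary.

To rule out the pair $(10/7,1/5)$, we adapt an example of Sj\"olin \cite{Sj}. Let
\[
\phi(\xi)=g(\xi_1)+\xi_2^2+\xi_3^2,\qquad g(s)=e^{-1/s}\sin(s^{-2})\quad(s>0),
\]
with $g=0$ for $s\le0$. For a large integer $k$, put $\delta=e^{-k}$ and $R=[k^{-1},k^{-1}+k^{-2}]\times[0,\delta^{1/2}]^2$. The graph over $R$ lies in a box of volume $O(k^{-2}\delta^2)$, and $|H|\gtrsim\delta k^6$ on a fixed proportion of $R$. By Knapp's example, (\ref{res}) with $(p,a)=(10/7,1/5)$ would give
\[
k^{-4/5}\delta^{6/5}\lesssim\int_R|H|^{1/5}\,d\xi\lesssim(k^{-2}\delta^2)^{3/5}=k^{-6/5}\delta^{6/5}.
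\]
This is false for large $k$.

Finally, let $\phi=u^2$ with $u=|\xi|^2-1$, so that $H=16u^2(4u+8|\xi|^2)$. Let $\psi\ge0$ be a smooth bump function supported in the interior of $Q$, near a point of the unit sphere at which $\psi>0$. Taking $u$ as a coordinate, we find for large $t$ that
\[
\Big|\int e^{it\phi}|H|^a\psi\,d\xi\Big|\approx t^{-1/2-a}.
\]
The left side is at most a constant times the $L^{r'}\to L^r$ norm of $W_{t,a}$. So the estimate of Theorem \ref{damp} requires $\frac12+a\ge3(\frac12-\frac1r)$. For $r>4$ this fails when $a$ is close to $\frac12-\frac1r$, which completes the proof of that theorem.

\begin{thebibliography}{99}
\bibitem{Be} W. Beckner, Inequalities in Fourier analysis, Ann. of Math. 102 (1975).
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{BD} J. Bourgain and C. Demeter, The proof of the $\ell^2$ decoupling conjecture, Ann. of Math. 182 (2015).
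\bibitem{BG} J. Bourgain and L. Guth, Bounds on oscillatory integral operators based on multilinear estimates, Geom. Funct. Anal. 21 (2011).
\bibitem{CKZ} A. Carbery, C. Kenig and S. Ziesler, Restriction for homogeneous polynomial surfaces in $\R^3$, arXiv:1108.4123.
\bibitem{CDMM} M. Cowling, S. Disney, G. Mauceri and D. M\"uller, Damping oscillatory integrals, Invent. Math. 101 (1990).
\bibitem{DW} C. Demeter and S. Wu, Restriction and decoupling estimates for the hyperbolic paraboloid in $\R^3$, preprint, 2025.
\bibitem{GMO} L. Guth, D. Maldague and C. Oh, $l^2$ decoupling theorem for surfaces in $\R^3$, preprint, 2024.
\bibitem{HN} P. Hartman and L. Nirenberg, On spherical image maps whose Jacobians do not change sign, Amer. J. Math. 81 (1959).
\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{IM} I. Ikromov and D. M\"uller, \emph{Fourier Restriction for Hypersurfaces in Three Dimensions and Newton Polyhedra}, Princeton University Press, 2016.
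\bibitem{Ke} D. Kemp, Decouplings for surfaces of zero curvature, preprint, 2019.
\bibitem{KPV} C. Kenig, G. Ponce and L. Vega, Oscillatory integrals and regularity of dispersive equations, Indiana Univ. Math. J. 40 (1991).
\bibitem{LO} S. Lee and S. Oh, Damping oscillatory integrals of convex analytic functions, arXiv:2505.15492.
\bibitem{Li} J. Li, $L^2$ affine Fourier restriction theorems for smooth surfaces in $\R^3$, arXiv:2210.15015.
\bibitem{LY} J. Li and T. Yang, Decoupling for smooth surfaces in $\R^3$, preprint, 2021.
\bibitem{Ob} D. Oberlin, A uniform Fourier restriction theorem for surfaces in $\R^d$, arXiv:1010.0531.
\bibitem{Pa} L. Palle, Strichartz estimates for mixed homogeneous surfaces in three dimensions, arXiv:2004.07751.
\bibitem{PS} D. H. Phong and E. M. Stein, Damped oscillatory integral operators with analytic phases, Adv. Math. 134 (1998).
\bibitem{PrS} M. Pramanik and A. Seeger, $L^p$ regularity of averages over curves and bounds for associated maximal operators, Amer. J. Math. 129 (2007).
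\bibitem{Shi} Z. Shi, Uniform estimates for oscillatory integral operators with polynomial phases, arXiv preprint, 2018.
\bibitem{Sj} P. Sj\"olin, Fourier multipliers and estimates of the Fourier transform of measures carried by smooth curves in $\R^2$, Studia Math. 51 (1974).
\bibitem{St} B. Stovall, Linear and bilinear restriction to certain rotationally symmetric hypersurfaces, arXiv:1710.07683.
\end{thebibliography}
\end{document}
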